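\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\NN}{\mathcal N}
\newcommand{\II}{\mathcal I}
\newcommand{\RR}{\mathcal R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathsf K}
\newcommand{\Sp}{\mathsf S}
\newcommand{\ii}{\mathbf i}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\MA}{MA}

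\title[Super-roughness of lozenge tilings]{Super-roughness of lozenge tilings\\ with independent random weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study lozenge tilings of the $L\times L$ torus in which the lozenges of one type carry independent Gamma distributed weights. Without disorder, smooth linear statistics of the height function have bounded variance. We prove that disorder destroys this property: near every slope, on average over the external field, the variance is at least $c\log L$. This is the order predicted by the theory of the super-rough phase of Cardy--Ostlund and Toner--DiVincenzo. The proof rests on an exact formula for the law of the spectral curve of the model. The formula implies that the areas of the holes of the amoeba behave locally as independent exponential variables, and the logarithm then comes from the Ajtai--Koml\'os--Tusn\'ady phenomenon in optimal matching.
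\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A lozenge tiling of a domain of size $L$ is encoded by its height function $h$. The global behavior of a random tiling is read off from the linear statistics
\begin{equation}\label{eq:lin}
 \frac1{L^2}\sum_v f(v/L)\bigl(h(v)-\mathbb E h(v)\bigr)
\end{equation}
with smooth $f$. Bufetov and Gorin \cite{BG} found a general criterion under which such statistics, for tilings and for many other particle systems, have a Gaussian limit with no further normalization. Their criterion was designed to tolerate perturbations of the measure. Here we ask whether its conclusion survives one of the basic perturbations of statistical mechanics, \emph{quenched disorder}, in which lozenges receive independent random weights.

Physicists have long predicted that it does not. A disordered tiling is expected to be in the \emph{super-rough} phase of Cardy and Ostlund \cite{CO} and Toner and DiVincenzo \cite{TD}. In this phase the variance of a height difference at distance $r$ grows like $(\log r)^2$ instead of $\log r$, and the variance of \eqref{eq:lin} grows like $\log L$ instead of staying bounded. The prediction is supported by field theory \cite{GLL} and by simulations \cite{ZLH,PRL}. To our knowledge, no growth beyond that of the Gaussian Free Field has been proved for tilings with independent weights.

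We prove such a statement, with the predicted order. Give the lozenges of one type on the $L\times L$ torus independent Gamma weights with an arbitrary shape parameter, so that the disorder may be as weak or as strong as one likes. Then
\begin{enumerate}
\item smooth linear statistics of the height function have variance at least $c\log L$, on average over the external fields producing slopes in any prescribed open set (Theorem \ref{th:main});
\item the law of the spectral curve of the tiling is given by an explicit density (Theorem \ref{th:law}).
\end{enumerate}
The second result holds for every $L$ and is the main tool for the first.

Several parts of the prediction remain open. We do not prove a matching upper bound, a bound for each individual value of the field, or the $(\log r)^2$ law for pointwise differences. The Gamma distribution is essential for our argument.

\subsection{Previous work on the subject}
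The closest rigorous results are the following.
\begin{itemize}
\item For deterministic weights, convergence of \eqref{eq:lin} to the Gaussian Free Field is known in many domains \cite{Ke,Pet,BG,BG2}, recently including a large class of simply connected polygons \cite{Hu}. For the torus see \cite{BT,Dub}. The same limit appears in some non-determinantal models \cite{GMT,DKLM}.
\item Bufetov, Petrov and Zografos \cite{BPZ} applied Schur generating functions to domino tilings in a random environment, and Moulard and Toninelli \cite{MT} studied a related model on the torus. In both works the disorder is constant along lines. It is thus strongly correlated, and the phenomena are different.
\item Gamma weights are known to make directed polymers solvable \cite{Sep,COSZ}. Our model is a dense system of non-intersecting log-gamma polymers. Duits and Van Peski \cite{DVP} introduced the Aztec diamond with independent Gamma weights. Motivated by super-roughness, they showed that its free energy has no phase transition and found anomalous fluctuations of the turning points on the boundary. Our results concern the bulk.
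\item Garban and Sep\'ulveda \cite{GS} proved a logarithmic lower bound for pointwise fluctuations in a random-phase model which is also expected to be super-rough. This is the order of the Gaussian Free Field.
\end{itemize}

\subsection{Continuous models}
The effect is caused by the discreteness of heights. Consider a real-valued surface with energy $\sum_e(\nabla h(e)-\xi_e)^2$, where the $\xi_e$ are independent, centered and of unit variance. The thermal average of $\nabla h$ is the orthogonal projection of $\xi$ onto gradients, so \eqref{eq:lin} has bounded variance. First-order perturbation theory in the disorder gives the same answer for tilings, and misses the logarithm.

\subsection{Spectral curve method}
We regard the whole torus as one fundamental domain of a periodic dimer model. By the theory of Kenyon, Okounkov and Sheffield \cite{KOS,KO}, its spectral curve is a Harnack curve. The amoeba of this curve lies in the plane of external fields and has about $L^2/2$ holes, whose areas $A_j$ are indexed by lattice points $j$. The gradient of the Ronkin function sends a field to the corresponding slope, and it transports Lebesgue measure to
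\begin{equation}\label{eq:mu}
 \mu=\pi^2\,ds+\sum_j A_j\delta_j .
\end{equation}

The areas $A_j$ are action variables of the integrable system of Goncharov and Kenyon \cite{GK}. This is essentially contained in the theorem of George and Inchiostro \cite{GI} that the spectral transform is a Poisson map, and we give a short direct proof of the statement we need. We observe that independent Gamma weights form a Gibbs measure for this system, which yields the joint density of the $A_j$. One-dimensional precedents are the tridiagonal models of \cite{DE} and Spohn's treatment of the Toda chain \cite{Sp}.

The logarithmic derivatives of this density are values of a positive harmonic function on the spectral curve. A Harnack inequality shows that they are almost constant on most mesoscopic blocks, so there the $A_j$ look like independent exponential variables. Finally, Ajtai, Koml\'os and Tusn\'ady \cite{AKT} discovered that in two dimensions a measure with such independent fluctuations is at transport distance at least $c\sqrt{\log L}$, per unit mass, from any deterministic measure. Therefore the map from fields to slopes has to fluctuate by this amount.

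\subsection{Organization of the article}
Section \ref{sec:main} contains the statements and the facts on Harnack curves that we quote. The law of the curve is derived in Section \ref{sec:law}. Section \ref{sec:tech} collects analytic lemmas, Section \ref{sec:local} describes the local statistics of the holes, and Section \ref{sec:proof} completes the proof of Theorem \ref{th:main}.

\subsection{Notation}
We write $\NN=\{s\in\R^2: s_1,s_2\ge0,\ s_1+s_2\le L\}$ and $\tau(s)=L-s_1-s_2$. The set of lattice points in the interior of $\NN$ is $\II$, so that $|\II|=(L-1)(L-2)/2$. The disc of radius $r$ around $x$ is $D(x,r)$. The constants $c,C>0$ may change from line to line and do not depend on $L$. For a convex function $\phi$ we view $\Delta\phi$ as a positive measure, and $\MA(\phi)$ is the Monge--Amp\`ere measure, which assigns to a set the area of its image under the subdifferential of $\phi$.

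\section{Main results}\label{sec:main}

\subsection{The model}
Let $L\ge3$, $\T=(\Z/L\Z)^2$, $e_0=(0,0)$, $e_1=(1,0)$ and $e_2=(0,1)$. The hexagonal graph on the torus has a white and a black copy of $\T$ as its vertices. The white vertex $v$ is joined to the black vertex $v+e_i$ by an edge of \emph{type} $i$. Perfect matchings of this graph are lozenge tilings of the torus.

Given a matching, let $i(v)$ be the type of the edge covering the white vertex $v$. The steps $v\to v+e_{i(v)}$ with $i(v)\neq0$ form disjoint closed paths, which are the level lines of the height function. For a smooth function $\chi$ on $\R^2/\Z^2$ put
\[
 \LL_\chi=\frac1L\sum_{v\in\T}\chi(v/L)\,e_{i(v)}\in\R^2 .
\]
The vector $e_{i(v)}$ is the rotated discrete gradient of the height function. Hence, if $\chi$ is supported in a small disc, summation by parts turns the two components of $\LL_\chi$ into statistics of the form \eqref{eq:lin}, before centering. For $\chi\equiv1$ we get the total \emph{winding} $W\in\NN\cap\Z^2$ of the paths, and $W/L$ is the slope of the tiling.

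Fix $\theta>0$, and let $g_v$, $v\in\T$, be independent with density $g^{\theta-1}e^{-g}/\Gamma(\theta)$. For an \emph{external field} $b\in\R^2$, give a matching the weight
\[
 \prod_{v:\,i(v)=0}g_v\ \prod_{v:\,i(v)=1}e^{b_1}\prod_{v:\,i(v)=2}e^{b_2}
 =e^{L\,b\cdot W}\prod_{v:\,i(v)=0}g_v .
\]
We denote by $\langle\cdot\rangle_b$ the expectation under the resulting probability measure on matchings, and by $\E$ the expectation over $g$. With $B=Lb$, let $F(B)$ be the logarithm of the sum of the weights. It is convex, and $\nabla F(B)=\langle W\rangle_b$.

\subsection{Main result: growth of fluctuations}

\begin{theorem}\label{th:main}
Fix $\theta>0$ and a nonempty open subset $\mathcal O$ of the triangle $\{\rho_1,\rho_2>0,\ \rho_1+\rho_2<1\}$. There exist $c,M>0$ with the following property. Let
\[
 \BB_L=\bigl\{b\in\R^2:\ |b|\le M,\ L^{-1}\E\langle W\rangle_b\in\mathcal O\bigr\}.
\]
Then for every smooth $\chi$ with $\int\chi=1$ and all sufficiently large $L$,
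\begin{equation}\label{eq:main}
 \int_{\BB_L}\E\,\bigl|\langle\LL_\chi\rangle_b-\E\langle\LL_\chi\rangle_b\bigr|\,db\ \ge\ c\sqrt{\log L}.
\end{equation}
In particular,
\[
 \int_{\BB_L}\E\Bigl\langle\bigl|\LL_\chi-\E\langle\LL_\chi\rangle_b\bigr|^2\Bigr\rangle_b\,db\ \ge\ \frac{c^2}{\pi M^2}\log L .
\]
\end{theorem}

The second bound follows from the first by the Cauchy--Schwarz inequality. The function $\chi$ may have arbitrarily small support, so the theorem applies to the height function in any fixed macroscopic patch of the torus.

\begin{remark}
For any \emph{deterministic} weights the variance of $W$, averaged in the same way, is bounded. Indeed, it equals $\Delta F(Lb)$, and $|\nabla F|\le L$, so the divergence theorem gives
\[
 \int_{|b|\le M}\bigl\langle|W-\langle W\rangle_b|^2\bigr\rangle_b\,db\le2\pi M .
\]
The growth in Theorem \ref{th:main} is thus a sample-to-sample effect.
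\end{remark}

\subsection{Preliminaries on spectral curves}\label{sec:prelim}
In this subsection the edges have arbitrary positive weights $e^{\kappa(e)}$. Lift them to the infinite hexagonal graph. The Kasteleyn operator $\KK$ has entries $e^{\kappa(e)}$ on edges of type $0$ and $-e^{\kappa(e)}$ on the other edges. Let $\KK(z,w)$ be its restriction to functions that get multiplied by $z$ and $w$ under the shifts by $Le_1$ and $Le_2$. Then
\begin{equation}\label{eq:P}
 P(z,w)=\det\KK(z,w)=\sum_{j\in\NN\cap\Z^2}(-1)^{j_1+j_2+j_1j_2}p_j\,z^{j_1}w^{j_2},
\end{equation}
where $p_j>0$ is the total weight of matchings with $W=j$. The \emph{spectral curve} is $\{P=0\}$. Its \emph{amoeba} is its image under the map $B=(\log|z|,\log|w|)$. The \emph{Ronkin function} $\RR(B)$ is the average of $\log|P|$ over the torus $|z|=e^{B_1}$, $|w|=e^{B_2}$.

A gauge transformation multiplies the weights of all edges at a vertex by a common factor, and does not change the curve. A \emph{zigzag} is a cycle using edges of only two types, and its weight is the alternating product of the weights of its edges. There are three families of $L$ zigzags. Up to signs, their weights are the $3L$ \emph{boundary points} at which the curve meets the coordinate lines of $\mathbb{CP}^2$.

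We use the following results.

\begin{enumerate}[(H1)]
\item (\cite{KOS,MR,PR}) The spectral curve is a Harnack curve. The function $\RR$ is convex and $\nabla\RR\in\NN$. On each component of the complement of the amoeba $\nabla\RR$ is a lattice point. The bounded components, or \emph{holes}, correspond to distinct points $j\in\II$. We let $A_j$ be the area of the hole $j$, and $A_j=0$ if it is absent.

Suppose that all $A_j>0$. Then the curve is smooth in $(\C^*)^2$. Its real locus consists of ovals $\gamma_j$, which project onto the boundaries of the holes, and one outer component. The real locus cuts the curve into two halves. For one of them, denoted $X$, the map $B$ is a diffeomorphism onto the interior of the amoeba, and $s=\nabla\RR(B)$ is a diffeomorphism onto $\operatorname{int}\NN\setminus\II$. On $X$ we have $\det D^2\RR=\pi^{-2}$ and
\begin{equation}\label{eq:hol}
 \log z=B_1+\ii\pi s_2,\qquad \log w=B_2-\ii\pi s_1\pmod{\ii\pi\Z}.
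\end{equation}

\item (\cite{KO}) A Harnack curve of degree $L$ is determined by its boundary points, which may coincide, and by the vector $A=(A_j)$. For given boundary points, $A$ can be any element of $[0,\infty)^{\II}$. This parametrization by boundary points and areas is a homeomorphism.

\item (\cite{KO}, see also \cite{BCT}) Fix a black vertex $o$. Suppose that the boundary points are distinct and all $A_j>0$. Then the cofactors of the column $o$ of $\KK(z,w)$ have exactly $|\II|$ common zeros in $(\C^*)^2$. These zeros are simple, and there is one of them, $q_j$, on each $\gamma_j$. For fixed zigzag weights, the map sending a gauge class to its curve and the points $(q_j)$ is a bijection onto the set of such Harnack curves, with the given boundary points, equipped with one point on each oval.
\end{enumerate}

When all $A_j>0$, (H1) shows that for $f$ supported in the interior of $\NN$,
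\begin{equation}\label{eq:transport}
 \int_{\R^2}f(\nabla\RR(B))\,dB=\int f\,d\mu ,
\end{equation}
with $\mu$ given by \eqref{eq:mu}.

We also need the variation of the areas. Suppose that the projective curve is smooth and all $A_j>0$, and let $\delta P$ be a real variation of the coefficients indexed by $\II$. Orient $\gamma_j$ counterclockwise in the $B$-plane. Differentiating $A_j=-\oint_{\gamma_j} B_2\,dB_1$ gives
\begin{equation}\label{eq:varpi}
 \delta A_j=\oint_{\gamma_j}\varpi,\qquad \varpi=\frac{\delta P}{w\,\pa_wP}\,\frac{dz}{z}.
\end{equation}
The form $\varpi$ is holomorphic on the projective curve and real on the real locus. A holomorphic form with zero periods over all $\gamma_j$ vanishes. Hence the curve depends smoothly on $A$.

\subsection{Main result: the law of the spectral curve}
Return to the weights $g_v$ on edges of type $0$ and $1$ on the other edges. Two families of zigzag weights are the products of $g_v$ along rows and along columns. The zigzags of the third family all have weight $1$. For $d\in\Z/L\Z$ put
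\[
 S_d=\sum_{v_1+v_2=d}g_v,\qquad \Sp=\prod_dS_d,\qquad \varkappa=\Sp^{-1/L}\sum_dS_d .
\]
Let $\FF$ be the $\sigma$-algebra generated by the row products, the column products and the ratios $S_d/S_{d'}$. The number $\varkappa$ is $\FF$-measurable. We will see that $\Sp$ is a function of $P$. By (H2), given $\FF$ it is therefore a function $\Sp(A)$ of the areas.

\begin{theorem}\label{th:law}
Conditionally on $\FF$, the vector $A$ has a density on $(0,\infty)^{\II}$ proportional to
\[
 e^{-\HH(A)},\qquad \HH(A)=\varkappa\,\Sp(A)^{1/L}.
\]
\end{theorem}

\section{Formula for the law of the curve}\label{sec:law}

\subsection{Areas as action variables}
The logarithms $\kappa$ of the weights, taken modulo gauge, form a real vector space $\mathcal X$ of dimension $L^2+1$. Its dual is the space of \emph{flows}, by which we mean functions on edges whose sum at every vertex is zero. The logarithm of a zigzag weight is the flow equal to $\pm1$ alternately along the zigzag. These flows span a space of dimension $3L-1$. Their common level sets in $\mathcal X$, which we call \emph{leaves}, are translates of one subspace of dimension $2|\II|$. We fix a Lebesgue measure on this subspace and use it on all leaves.

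\begin{proposition}\label{prop:liouville}
There is a constant $a_L>0$ such that, for every leaf, the map $A$ pushes its Lebesgue measure forward to $a_L$ times the Lebesgue measure on $[0,\infty)^{\II}$.
\end{proposition}

For two flows $\eta,\eta'$ and a vertex $u$ with incident edges $\epsilon_0,\epsilon_1,\epsilon_2$ of types $0,1,2$, let $[\eta,\eta']_u=\eta(\epsilon_1)\eta'(\epsilon_2)-\eta(\epsilon_2)\eta'(\epsilon_1)$. Put
\[
 \eta\wedge\eta'=\frac12\Bigl(\sum_{u\text{ black}}+\sum_{u\text{ white}}\Bigr)[\eta,\eta']_u,\qquad
 \{\eta,\eta'\}=\frac12\Bigl(\sum_{u\text{ black}}-\sum_{u\text{ white}}\Bigr)[\eta,\eta']_u .
\]
Up to normalization, the second form is the Poisson bracket of \cite{GK}. If $\eta$ is a zigzag flow, then $[\eta,\eta']_u$ is, up to a global sign, the value of $\eta'$ on the edge that leaves the zigzag at $u$. Since $\eta'$ is a flow, $\{\eta,\eta'\}=0$. So $\{\cdot,\cdot\}$ defines a bivector on the leaves, which is constant and is the same for all of them.

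A flow can be viewed as a closed $1$-form on the dual triangulation, constant on each triangle, and $\eta\wedge\eta'$ is the integral of the wedge product. Hence
\begin{equation}\label{eq:wedge}
 \eta\wedge\eta'=\det(\per\eta,\per\eta'),\qquad \per\eta=\frac1L\sum_{i=1,2}\ \sum_{\epsilon\text{ of type }i}\eta(\epsilon)\,e_i .
\end{equation}
The definition of $\eta\wedge\eta'$ also makes sense for quasi-periodic flows on the infinite graph with mutually inverse multipliers. If the multipliers differ from $(1,1)$, then $\eta$ has a primitive $f$ with the same multipliers, after adjusting the additive constant. Applying Stokes' theorem to the periodic form $f\eta'$, we get $\eta\wedge\eta'=0$ in this case.

\begin{lemma}\label{lem:darboux}
In the setting of {\rm(H3)}, let $(x_j,y_j)$ be the image of $q_j$ in the $B$-plane. Then $\{dx_j,dy_k\}=\delta_{jk}$ and $\{dx_j,dx_k\}=\{dy_j,dy_k\}=0$.
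\end{lemma}

\begin{proof}
Let $\KK^\circ$ be the matrix $\KK(z,w)$ with the column $o$ removed. At $q_j$ it has a one-dimensional kernel and a two-dimensional cokernel. The kernel is spanned by a real function $\psi_j$ on black vertices with multipliers $q_j$, which satisfies $\KK\psi_j=0$ and vanishes at the translates of $o$. The cokernel consists of the functions $\phi$ on white vertices, with the inverse multipliers, such that $\phi\KK=0$ away from the translates of $o$.

For such $\phi$ and for any $k$, the function
\[
 \phi\KK\psi_k:\ (u,u')\mapsto\phi(u)\KK(u,u')\psi_k(u')
\]
is a flow on the infinite graph. At the translates of $o$ this holds because $\psi_k$ vanishes there. The flow is periodic exactly when $k=j$.

When the weights vary, $\KK^\circ$ keeps a kernel at the moving point $q_j$. By first-order perturbation theory, for $\eta=\phi\KK\psi_j$ we have
\[
 \sum_\epsilon\eta(\epsilon)\,d\kappa(\epsilon)+\per\eta\cdot(dx_j,dy_j)=0 .
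\]
Since $q_j$ is a simple zero, $\phi\mapsto\per\eta$ is invertible. Thus $-dx_j$ and $-dy_j$ are the flows $\phi\KK\psi_j$ with periods $e_1$ and $e_2$.

Now take $\eta=\phi\KK\psi_j$ and $\eta'=\phi'\KK\psi_k$, with $\phi$ in the cokernel at $q_j$ and $\phi'$ in the cokernel at $q_k$. Exchange the right factors: $\tilde\eta=\phi\KK\psi_k$ and $\tilde\eta'=\phi'\KK\psi_j$. At a black vertex $u$ the product $\psi_j(u)\psi_k(u)$ factors out, so $[\tilde\eta,\tilde\eta']_u=[\eta,\eta']_u$. At a white vertex the product $\phi(u)\phi'(u)$ factors out, so $[\tilde\eta,\tilde\eta']_u=-[\eta,\eta']_u$. Therefore
\[
 \{\eta,\eta'\}=\tilde\eta\wedge\tilde\eta' .
\]
For $j\ne k$ the right side is zero, because the multipliers are nontrivial. For $j=k$ it equals $\eta\wedge\eta'$, and \eqref{eq:wedge} finishes the proof.
\end{proof}

The exchange of factors is reminiscent of the origami map of \cite{KLRR}.

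\begin{proof}[Proof of Proposition \ref{prop:liouville}]
First take a leaf with distinct boundary points. The weights with a singular curve form a proper analytic subset of it, which we discard. By Lemma \ref{lem:darboux}, the functions $x_j,y_j$ are local coordinates in which a constant bivector is standard. Hence the Lebesgue measure of the leaf is $a_L\bigl|\bigwedge_jdx_j\wedge dy_j\bigr|$, with $a_L$ independent of the leaf.

By (H2) and (H3) the leaf is fibered over $(0,\infty)^{\II}$ with fibers $\prod_j\gamma_j$. Locally in $A$, parametrize $\gamma_j$ by an angle $\varphi_j$. Then
\[
 \bigwedge_jdx_j\wedge dy_j=\pm\det[m_{jk}]\,dA\,d\varphi,\qquad
 m_{jk}=\frac{\pa x_j}{\pa A_k}\frac{\pa y_j}{\pa\varphi_j}-\frac{\pa y_j}{\pa A_k}\frac{\pa x_j}{\pa\varphi_j}.
\]
The determinant does not vanish, so its sign is constant on a fiber. Its $j$th row involves only the angle $\varphi_j$, and $\oint m_{jk}\,d\varphi_j=\pa A_j/\pa A_k=\delta_{jk}$. So its integral over a fiber is $1$, which proves the claim for this leaf.

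To reach all leaves by continuity, it suffices to check that the continuous map sending a gauge class to its zigzag weights and areas is proper. If these data stay in a compact set, then by (H2) all ratios $p_j/p_{(0,0)}$ are bounded. Hence the weight of any matching is at most a constant times the geometric mean of the weights of the three matchings that use a single edge type. The barycenter of these three matchings gives mass $1/3$ to each edge, so it lies in the relative interior of the matching polytope. This bounds $\kappa$ in $\mathcal X$.
\end{proof}

\subsection{Gamma weights}

\begin{lemma}\label{lem:infinity}
Let $P_k$ be the homogeneous part of $P$ of degree $k$. For our weights,
\[
 P_L(z,w)=\pm\bigl(w-(-1)^Lz\bigr)^L,\qquad P_{L-1}\bigl(z,(-1)^Lz\bigr)=\pm\,\Sp\,z^{L-1}.
\]
\end{lemma}

\begin{proof}
Write $z=\zeta_1^L$ and $w=\zeta_2^L$, and group the vertices according to $d=v_1+v_2$. Then $\KK(z,w)$ is conjugate to the operator $\psi\mapsto(G_d\psi_d-J\psi_{d+1})_d$. Here $G_d$ is the diagonal $L\times L$ matrix of the weights on the $d$th antidiagonal, and $J=\zeta_1\Pi+\zeta_2$, where $\Pi$ is the cyclic shift. Hence
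\[
 P=\pm(\det J)^L\det\Bigl(1-\prod_dJ^{-1}G_d\Bigr),\qquad \det J=w-(-1)^Lz ,
\]
with the product taken in the appropriate cyclic order. This gives $P_L$, and it gives $P_{L-1}=\pm\operatorname{tr}\prod_d\bigl(\operatorname{adj}(J)\,G_d\bigr)$. At $\zeta_2=-\zeta_1$ all entries of $\operatorname{adj}(J)$ are equal to the same number $\pm\zeta_1^{L-1}$, so the trace is $\pm z^{L-1}\prod_dS_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:law}]
The linear map sending $(\log g_v)$ to its gauge class has as its image the union of the leaves on which the third family of zigzags has weight $1$. Its kernel consists of the transformations $g_v\mapsto e^{\lambda_{v_1+v_2}}g_v$ with $\sum_d\lambda_d=0$. Such a transformation shifts $\ell_d=\log S_d-\frac1L\log\Sp$ by $\lambda_d$.

Thus the gauge class and the vector $(\ell_d)$ together are coordinates for $g$, and in these coordinates $\prod_vd\log g_v$ is a product of Lebesgue measures. The density of $g$ with respect to this measure is proportional to
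\[
 \prod_vg_v^{\theta}\cdot\exp\Bigl(-\sum_vg_v\Bigr),\qquad\text{and}\qquad \sum_vg_v=\varkappa\,\Sp^{1/L}.
\]
Conditioning on $\FF$ fixes $(\ell_d)$ and the leaf, and with them $\varkappa$ and $\prod_vg_v$. By Lemma \ref{lem:infinity} and (H2), $\Sp$ is a function of $A$ on the leaf. It remains to apply Proposition \ref{prop:liouville}.
\end{proof}

\section{Technical lemmas}\label{sec:tech}

In Sections \ref{sec:comparison} and \ref{sec:harmonic} we fix the row and column products, and let $A$ range over $(0,\infty)^{\II}$. We assume that the row products are distinct, and likewise the column products; this holds almost surely. Every $A$ comes from some weights $g$, because the map in Proposition \ref{prop:liouville} is proper and has dense image. In particular $\Sp(A)>0$.

By Lemma \ref{lem:infinity} the curve has a single point $q_\infty$ on the line at infinity. This point is smooth, so the whole projective curve is smooth. The function
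\[
 t=B_2-B_1+\ii\pi\tau(s)
\]
is a branch of $\log(\pm w/z)$ on $X$, by \eqref{eq:hol}. It is a local coordinate at $q_\infty$, in which $X$ is given by $\operatorname{Im}t>0$. Lemma \ref{lem:infinity} yields
\begin{equation}\label{eq:tentacle}
 \log z=\log\Sp-L\log t+O(t)\pmod{\ii\pi\Z},\qquad t\to0 .
\end{equation}

\subsection{Comparison of surface tensions}\label{sec:comparison}
Let $\sigma(s)=\sup_B(s\cdot B-\RR(B))$. This is a continuous convex function on $\NN$, and $\nabla\sigma=B$ on $\operatorname{int}\NN\setminus\II$. By \eqref{eq:transport}, $\MA(\sigma)=\mu$ in the interior of $\NN$. The restriction of $\sigma$ to a side of $\NN$ depends only on the coefficients of $P$ on this side, so it does not depend on $A$.

Let $\sigma,\sigma'$ correspond to $A,A'$. Recall that $\MA(\sigma+\psi)\ge\MA(\sigma)+\MA(\psi)$ for convex $\psi$. The comparison principle for the Monge--Amp\`ere equation \cite[Chapter 1]{Gu} therefore gives, for continuous convex $\psi\le0$ on $\NN$,
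\begin{equation}\label{eq:comparison}
 \MA(\psi)\ge\sum_j(A'_j-A_j)_+\,\delta_j\quad\Longrightarrow\quad\sigma+\psi\le\sigma' .
\end{equation}

\begin{lemma}\label{lem:comparison}
{\rm(a)} Suppose that $A$ and $A'$ differ in at most $n^2$ coordinates, and that in these coordinates both are at most $n^3$. Then $\|\sigma-\sigma'\|_\infty\le2Ln^{7/2}$.

{\rm(b)} Let $V$ be a compact subset of the open unit triangle. Suppose that $A'_j\le A_j+1$ for $j\in LV$, and $A'_j=A_j$ otherwise. Then $\Sp(A')\le e^{CL}\,\Sp(A)$, where $C=C(V)$.
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:comparison} in both directions with $\psi(s)=n^{3/2}\sum_j(|s-j|-2L)$, where $j$ runs over the coordinates in question.

For (b), let $\phi_1$ be the piecewise linear interpolation of $x^2/2$ at the integers. The function $\phi(s)=\phi_1(s_1)+\phi_1(s_2)$ has Monge--Amp\`ere mass $1$ at each lattice point. Take $\psi=\max(\phi-L^2,-CL\tau)$, with $C$ so large that $\psi=\phi-L^2$ near $LV$. Then \eqref{eq:comparison} gives
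\[
 \sigma-\sigma'\le CL\tau .
\]
Let $s$ approach the midpoint of the side $\tau=0$ along the line $s_1=s_2$. The corresponding point of $X$ tends to $q_\infty$. By \eqref{eq:hol} and \eqref{eq:tentacle} we have $\pi s_2=L(\pi-\arg t)+o(1)$, so $\arg t\to\pi/2$ and $|t|\sim\pi\tau$. Hence along this line
\[
 \frac{d\sigma}{d\tau}=-\frac{B_1+B_2}2=-\log\Sp(A)+L\log(\pi\tau)+o(1),\qquad\tau\to0 .
\]
The same holds for $\sigma'$. Therefore $(\sigma-\sigma')/\tau\to\log\Sp(A')-\log\Sp(A)$, and (b) follows.
\end{proof}

\subsection{Harmonic functions}\label{sec:harmonic}
We identify $X$ with $\operatorname{int}\NN\setminus\II$ by the map $s$, so that the oval $\gamma_j$ is collapsed to the point $j$. Call a continuous function on an open subset of $\operatorname{int}\NN$ \emph{$X$-harmonic} if it is harmonic for the complex structure of $X$ and has zero flux through each oval. Constants are $X$-harmonic. The maximum principle holds, since by Hopf's lemma an extremum of a nonconstant function on an oval would force a nonzero flux.

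\begin{lemma}\label{lem:frequency}
There is a positive $X$-harmonic function $\omega$ on $\operatorname{int}\NN$ such that
\[
 \frac{\pa\log\Sp}{\pa A_j}=\frac{\omega(j)}{\pi},\qquad j\in\II .
\]
\end{lemma}

\begin{proof}
Take the Poisson kernel of $X$ with singularity $\operatorname{Im}(-1/t)$ at $q_\infty$. Add to it the linear combination of the harmonic measures of the ovals that cancels its fluxes. This is possible because the matrix of fluxes of these harmonic measures is definite. The resulting function $\omega$ is $X$-harmonic and vanishes on the outer boundary away from $q_\infty$. It is positive by the maximum principle. As its fluxes vanish, $\omega=\operatorname{Im}\Phi$ for a single-valued holomorphic function $\Phi$ on $X$, and $\Phi=-1/t+O(1)$ at $q_\infty$.

Consider a variation as in \eqref{eq:varpi}. On the curve we have $dt=-\frac{z\pa_zP+w\pa_wP}{w\pa_wP}\frac{dz}z$. Hence $\varpi=(\delta\log z)\,dt$, where $\delta\log z$ is taken at fixed $t$. By \eqref{eq:tentacle}, $\varpi=(\delta\log\Sp+O(t))\,dt$ at $q_\infty$.

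Integrate $\Phi\varpi$ over the boundary of $X$, indented at $q_\infty$, and take the imaginary part. The outer boundary contributes nothing. The oval $\gamma_j$ is traversed clockwise in the $B$-plane and contributes $-\omega(j)\,\delta A_j$. The small half-circle contributes $\pi\,\delta\log\Sp$ in the limit. The total is zero by Cauchy's theorem.
\end{proof}

The next lemma is a Harnack inequality for a linearized Monge--Amp\`ere equation, cf.\ \cite{CG}. In two dimensions it follows from the classical length--area argument.

\begin{lemma}\label{lem:harnack}
Suppose that $D(x,4r)\subset\NN$ and $\Delta\sigma\bigl(D(x,4r)\bigr)\le\Lambda r^2$. Then every positive $X$-harmonic function $u$ on $D(x,4r)$ satisfies
\[
 \sup_{D(x,r)}u\le e^{2\Lambda}\inf_{D(x,r)}u .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hol}, the Hodge star of $X$ acts by $*ds_1=dB_2/\pi$ and $*ds_2=-dB_1/\pi$. Since $B=\nabla\sigma$, the Dirichlet energy of a function $f$ on $X$ is
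\[
 \int\nabla f\cdot\mathbf a\nabla f\,ds,\qquad
 \mathbf a=\frac1\pi\begin{pmatrix}\sigma_{22}&-\sigma_{12}\\-\sigma_{12}&\sigma_{11}\end{pmatrix}.
\]
Here $\det\mathbf a=1$. So with $k=\operatorname{tr}\mathbf a$ we have $k^{-1}\le\mathbf a\le k$, and $\int_{D(x,4r)}k\,ds\le\Lambda r^2$.

Let $\xi(s)$ be a cutoff equal to $1$ on $D(x,2r)$ and to $0$ outside $D(x,3r)$, with $|\nabla\xi|\le1/r$. The function $\xi^2/u$ is constant on each oval, so Green's formula gives $\int\nabla u\cdot\mathbf a\nabla(\xi^2/u)\,ds=0$. By the Cauchy--Schwarz inequality,
\[
 \int_{D(x,2r)}\nabla\log u\cdot\mathbf a\nabla\log u\,ds\le4\int\nabla\xi\cdot\mathbf a\nabla\xi\,ds\le4\Lambda .
\]
Another application of the same inequality gives
\[
 \int_{D(x,2r)}|\nabla\log u|\,ds\le(\Lambda r^2)^{1/2}(4\Lambda)^{1/2}=2\Lambda r .
\]
Hence on some circle around $x$, with radius in $(r,2r)$ and avoiding $\II$, the oscillation of $\log u$ is at most $2\Lambda$. The maximum principle finishes the proof.
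\end{proof}

\subsection{Free energy and Ronkin function}

\begin{lemma}\label{lem:ronkin}
Fix $M>0$ and let $U=D(0,ML)$. There is $C=C(M,\theta)$ such that
\begin{align}
 \int_U|\nabla F-\nabla\RR|\,dB&\le CL^2\quad\text{for every }g,\label{eq:FR}\\
 \E\int_U|\nabla F-\E\nabla F|\,dB&\le CL^{5/2}.\label{eq:conc}
\end{align}
\end{lemma}

\begin{proof}
Let $U'=D(0,(M+1)L)$. If $F_1,F_2$ are convex with gradients bounded by $L$, then for $1\le h\le L$,
\begin{equation}\label{eq:convex}
 \int_U|\nabla F_1-\nabla F_2|\le\frac Ch\int_{U'}|F_1-F_2|+ChL^2 .
\end{equation}
Indeed, the derivative $\pa_iF_1(B)$ differs from the forward difference quotient with step $h$ by at most $\pa_iF_1(B+he_i)-\pa_iF_1(B)$. The integral of this quantity along a line in the direction $e_i$ is at most $2hL$. The same applies to $F_2$.

Replacing $g_v$ by $g'_v$ changes $F(B)$ by at most $|\log g_v-\log g'_v|$. So $\Var F(B)\le CL^2$ by the Efron--Stein inequality. Applying \eqref{eq:convex} to $F$ and $\E F$ with $h=\sqrt L$ gives \eqref{eq:conc}.

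For \eqref{eq:FR} we use $h=1$, and it suffices to show that $\int_{U'}(F-\RR)\le CL^2$. Note that $\log|P|\le F(B)$ on the torus over $B$, so $\RR\le F$. On the other hand, \eqref{eq:P} gives Kasteleyn's formula
\[
 2e^{F(B)}=-P(z,w)+P(-z,w)+P(z,-w)+P(-z,-w),\qquad z=e^{B_1},\ w=e^{B_2}.
\]
Hence $\log|P|\ge F(B)-\log2$ at some point of this torus.

Fix $B$. Let $\ell$ be the tangent plane of $F$ at $B$, and put $\delta=\sup_{D(B,10)}(F-\ell)$. The function
\[
 (Z_1,Z_2)\mapsto\log|P(e^{Z_1},e^{Z_2})|-\ell(\operatorname{Re}Z)-\delta
\]
is subharmonic on $\C^2$ and nonpositive for $|\operatorname{Re}Z-B|\le10$. It is at least $-\delta-\log2$ at some point $Z^0$ with real part $B$. The ball of radius $10$ around $Z^0$ contains the product of $D(B,1)$ and a full period in the imaginary directions. So the sub-mean value inequality gives
\[
 \int_{D(B,1)}(F-\RR)\le\int_{D(B,1)}(\ell+\delta-\RR)\le C(\delta+1).
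\]
The function $F-\ell$ is convex and nonnegative, and vanishes at $B$. Hence $\delta$ is at most $C$ times its average over $\pa D(B,20)$, and this average is at most $C\,\Delta F(D(B,20))$. We integrate over $B$ and use that $\Delta F$ has mass at most $CL^2$ in a disc of radius $CL$, because $|\nabla F|\le L$.
\end{proof}

\subsection{A matching lower bound}
We need the following form of the theorem of \cite{AKT}. The proof by Lipschitz truncation follows the idea of \cite{AST}. Let $Q$ be a closed square of side $n$ that is a union of unit cells centered at lattice points. Let $a=(a_j)_{j\in Q}$ be uniformly distributed on the simplex $\{a_j\ge0,\ \sum a_j=1\}$.

\begin{lemma}\label{lem:akt}
For large $n$ there is a family of $2$-Lipschitz functions $f_a$ on $\R^2$, measurable in $a$ and vanishing outside $Q$, such that
\[
 \mathbb Ef_a(s)=0\ \text{ for all }s,\qquad \mathbb E\sum_{j\in Q}a_jf_a(j)\ge c\sqrt{\log n}.
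\]
\end{lemma}

\begin{proof}
Let $\|\xi\|_*$ be the supremum of $\sum_j\xi_jf(j)$ over $1$-Lipschitz functions $f$ vanishing outside $Q$. It suffices to show that $\mathbb E\|a-n^{-2}\|_*\ge c\sqrt{\log n}$. Indeed, we can then choose a measurable near-maximizer $f^0_a$ and put $f_a=f^0_a-\mathbb Ef^0_a$.

Let $Y$ be an independent Gamma variable with parameter $n^2$. The variables $\xi_j=Ya_j-1$ are independent centered exponentials. As $\|1\|_*\le n^3$, we have $\mathbb E\|\xi\|_*\le n^2\,\mathbb E\|a-n^{-2}\|_*+n^2$. So we must show that $\mathbb E\|\xi\|_*\ge cn^2\sqrt{\log n}$.

Extend $\xi$ to $Q$ as a function constant on the cells. This changes $\sum\xi_jf(j)$ into $\int\xi f$, with an error of at most $\sum|\xi_j|$. Solve $-\Delta u=\xi$ in $Q$ with zero boundary values. The Green function of $Q$ has gradient at most $C/|s-s'|$, and it is at least $c\log n$ for $s,s'$ in the same cell of the middle half of $Q$. By independence,
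\[
 \mathbb E\int|\nabla u|^2\ge cn^2\log n,\qquad \mathbb E\int|\nabla u|^4\le Cn^2(\log n)^2 .
\]
By the Lipschitz truncation lemma \cite{AF}, for each $\lambda>0$ there is a $C\lambda$-Lipschitz function $u_\lambda$, vanishing on $\pa Q$, that equals $u$ outside a set of area at most $C\lambda^{-4}\int|\nabla u|^4$. H\"older's inequality gives
\[
 \int\xi u_\lambda=\int\nabla u\cdot\nabla u_\lambda\ge\int|\nabla u|^2-C\lambda^{-2}\int|\nabla u|^4 .
\]
Take $\lambda$ to be a large constant times $\sqrt{\log n}$. Then the expectation of the right side is at least $cn^2\log n$, and it remains to divide by $C\lambda$.
\end{proof}

\section{Local statistics of the holes}\label{sec:local}

Fix a closed square $V\subset\mathcal O$. For an integer $n$, a \emph{block} is a square of the grid $(n\Z+\frac12)^2$ that is contained in $LV$. For a block $Q$ put
\[
 m_Q=\sum_{j\in Q}A_j,\qquad a_Q=(A_j/m_Q)_{j\in Q}.
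\]
Let $\FF_Q$ be the $\sigma$-algebra generated by $\FF$, $m_Q$ and the $A_j$ with $j\notin Q$. Let $d_Q$ be the total variation distance between the conditional law of $a_Q$ given $\FF_Q$ and the uniform law on the simplex. If the $A_j$ were independent exponential variables with a common rate, $d_Q$ would be zero.

\begin{proposition}\label{prop:local}
There is $\beta\in(0,1/12]$ such that, for $n=\lfloor L^\beta\rfloor$ and large $L$, one can find events $G_Q\in\FF_Q$ with the following properties:
\begin{enumerate}[\rm(i)]
\item on $G_Q$ we have $\|\sigma\|_\infty\le CL^2$ and $m_Q\le n^3$;
\item $\E[\mathbf 1_{G_Q}d_Q]\le Cn^{-6}$ for every block $Q$;
\item $\sum_Q\E[\mathbf 1_{G_Q}m_Q]\ge cL^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: most blocks are regular.} We have $\sigma\ge-\RR(0)\ge-F(0)\ge-\sum_v\log(2+g_v)$. Also, $\sigma$ is at most its largest value at a corner of $\NN$, which is $\max(0,-\sum_v\log g_v)$. By the law of large numbers, with probability tending to $1$,
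\begin{equation}\label{eq:apriori}
 \|\sigma\|_\infty\le C_0L^2,\qquad \HH(A)=\sum_vg_v\le2\theta L^2 .
\end{equation}
Fix $r_0>0$ so that the closed $9r_0$-neighborhood $V'$ of $V$ lies in the open unit triangle. By convexity, \eqref{eq:apriori} implies $|\nabla\sigma|\le CL$ near $LV'$. Hence $\Delta\sigma(LV')\le CL^2$ and $\sum_Qm_Q\le\MA(\sigma)(LV)\le CL^2$.

Let $s_Q$ be the center of $Q$. Call $A$ \emph{regular at $Q$} if $\|\sigma\|_\infty\le C_0L^2$, $m_Q\le n^3$, and
\[
 \Delta\sigma\bigl(D(s_Q,8r)\bigr)\le\Lambda r^2\qquad\text{for all }r\in[L^{2/3},r_0L].
\]
If the last condition fails, then the Hardy--Littlewood maximal function of the measure $\Delta\sigma|_{LV'}$ exceeds $c\Lambda$ on all of $Q$. By the weak maximal inequality we can fix $\Lambda$, independently of $\beta$, so that under \eqref{eq:apriori} the vector $A$ is regular at $9/10$ of the blocks or more, once $L$ is large.

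Let $G_Q$ be the event that \emph{some} vector $A'$, with the same coordinates outside $Q$ and the same sum $m_Q$, is regular at $Q$. This event belongs to $\FF_Q$. Since $n\le L^{1/12}$, Lemma \ref{lem:comparison}(a) gives $\|\sigma-\sigma'\|_\infty\le2L^{4/3}$ on $G_Q$. This proves (i).

\smallskip
\emph{Step 2: the rates are almost constant on a block.} Let $\xi$ be a smooth cutoff with $\mathbf 1_{D(s_Q,4r)}\le\xi\le\mathbf 1_{D(s_Q,8r)}$ and $\int|\Delta\xi|\le C$. On $G_Q$, for $r\in[L^{2/3},r_0L]$,
\[
 \Delta\sigma\bigl(D(s_Q,4r)\bigr)\le\int\sigma\,\Delta\xi\le\int\sigma'\Delta\xi+CL^{4/3}\le(\Lambda+C)r^2 .
\]
So Lemma \ref{lem:harnack} applies at all these scales. Apply it to $\omega$ with $r=r_0L$. Then apply it to $\omega-\inf_{D(s_Q,4r)}\omega$ and $\sup_{D(s_Q,4r)}\omega-\omega$, with $r=4^{-k}r_0L\ge L^{2/3}$ for $k=1,2,\dots$. At each step the oscillation of $\omega$ decreases by a fixed factor. Hence there is $\alpha>0$, independent of $\beta$, such that
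\[
 \max_Q\omega\le(1+CL^{-\alpha})\min_Q\omega .
\]
Write $\pa_j=\pa/\pa A_j$. By Lemma \ref{lem:frequency}, $\pa_j\HH=\HH\,\omega(j)/(\pi L)>0$. Therefore on $G_Q$
\begin{equation}\label{eq:rates}
 \max_{j,k\in Q}|\pa_j\HH-\pa_k\HH|\le CL^{-\alpha}\min_{j\in Q}\pa_j\HH .
\end{equation}
We now fix $\beta=\min(\alpha/9,1/12)$.

\smallskip
\emph{Step 3: proof of {\rm(ii)}.} By Theorem \ref{th:law}, given $\FF_Q$ the vector $a_Q$ has a density $\varrho$, relative to the uniform law, that is proportional to $e^{-\HH}$. By \eqref{eq:rates}, on $G_Q$ its gradient along the simplex satisfies
\[
 |\nabla\log\varrho|\le n\,m_Q\max_{j,k\in Q}|\pa_j\HH-\pa_k\HH|\le CnL^{-\alpha}\sum_{j\in Q}A_j\,\pa_j\HH .
\]
The $L^1$ Poincar\'e inequality holds on any convex domain with constant half the diameter \cite{AD}. So $d_Q\le C\,\E\bigl[\,|\nabla\log\varrho|\bigm|\FF_Q\bigr]$.

Integration by parts in the variable $A_j$ gives
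\[
 \int_0^xA_j\,\pa_j\HH\,e^{-\HH}\,dA_j\le\int_0^xe^{-\HH}\,dA_j\qquad\text{for all }x>0,
\]
and hence $\E[A_j\,\pa_j\HH]\le1$. Altogether $\E[\mathbf 1_{G_Q}d_Q]\le Cn^3L^{-\alpha}\le Cn^{-6}$.

\smallskip
\emph{Step 4: the holes are not small.} Let $\mathcal J$ be the set of lattice points in all blocks, so that $cL^2\le|\mathcal J|\le L^2$. Fix $E\subset\mathcal J$ with $|E|\ge|\mathcal J|/2$, and condition on $\FF$ and on the $A_j$ with $j\notin E$.

Suppose that some choice of $(A_j)_{j\in E}$ gives $\HH\le2\theta L^2$. Then Lemma \ref{lem:comparison}(b) shows that $\HH\le CL^2$ on the whole cube $(0,1]^E$. So the conditional normalizing constant is at least $e^{-CL^2}$. Since $e^{-\HH}\le1$, we get
\[
 \mathbf P\bigl(A_j\le\eps\text{ for all }j\in E,\ \HH\le2\theta L^2\bigr)\le\eps^{|E|}e^{CL^2}.
\]
There are at most $2^{L^2}$ sets $E$. Thus for a small fixed $\eps$, with probability tending to $1$, at least half of the $j\in\mathcal J$ have $A_j>\eps$.

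On this event, at least a third of the blocks have $A_j>\eps$ for a quarter or more of their points, and so have $m_Q\ge\eps n^2/4$. Together with Step 1, this shows that with probability tending to $1$ at least a fifth of the blocks satisfy both $G_Q$ and $m_Q\ge\eps n^2/4$. This proves (iii).
\end{proof}

\section{Proof of the growth of fluctuations}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take the blocks and events of Proposition \ref{prop:local}. For a block $Q$, let $f^Q_a$ be the family from Lemma \ref{lem:akt}. Define the random test function
\[
 f=\sum_Q\mathbf 1_{G_Q}\,f^Q_{a_Q}.
\]
It is $2$-Lipschitz, supported in $LV$, and bounded by $n$.

We compute expectations block by block, conditioning on $\FF_Q$ and replacing the law of $a_Q$ by the uniform law. By Proposition \ref{prop:local}(ii) and Lemma \ref{lem:akt},
\begin{equation}\label{eq:mean0}
 |\E f(s)|\le Cn^{-5}\qquad\text{for all }s\in\R^2 .
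\end{equation}
On $G_Q$, the integral of $f$ against $\mu$ over $Q$ equals $\pi^2\int_Qf\,ds+m_Q\sum_j(a_Q)_jf(j)$, and it is bounded by $Cn^4$. Therefore
\begin{equation}\label{eq:signal}
 \E\int f\,d\mu\ \ge\ \sum_Q\Bigl(c\sqrt{\log n}\ \E[\mathbf 1_{G_Q}m_Q]-Cn^{-2}\Bigr)\ \ge\ cL^2\sqrt{\log L}.
\end{equation}

If $f(\nabla\RR(B))\ne0$, then some $G_Q$ occurs and $B$ is a subgradient of $\sigma$ at a point of $LV$. By Proposition \ref{prop:local}(i) and convexity, $|B|<ML$ for a constant $M$. This is the constant $M$ of the theorem. With $U=D(0,ML)$, formula \eqref{eq:transport} becomes
\[
 \int f\,d\mu=\int_Uf(\nabla\RR)\,dB .
\]
By \eqref{eq:FR}, replacing $\nabla\RR$ with $\nabla F$ changes this integral by at most $CL^2$.

Put $\overline W(B)=\E\nabla F(B)$. This function is deterministic, so \eqref{eq:mean0} gives $\bigl|\E\int_Uf(\overline W)\,dB\bigr|\le CL^2$. Subtracting from \eqref{eq:signal}, we obtain for large $L$
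\begin{equation}\label{eq:final}
 \E\int_U\bigl|f(\nabla F)-f(\overline W)\bigr|\,dB\ \ge\ cL^2\sqrt{\log L}.
\end{equation}

Consider the part of $U$ outside $L\BB_L$. There $\overline W\notin L\mathcal O$, so $\overline W$ is at distance at least $cL$ from the support of $f$. Hence
\[
 |f(\nabla F)-f(\overline W)|\le\frac{Cn}L\,|\nabla F-\overline W| .
\]
By \eqref{eq:conc} this part contributes at most $CnL^{3/2}=o(L^2)$ to \eqref{eq:final}. On $L\BB_L$ we use that $f$ is $2$-Lipschitz. After the substitution $B=Lb$, this gives
\[
 \int_{\BB_L}\E\,\bigl|\langle W\rangle_b-\E\langle W\rangle_b\bigr|\,db\ \ge\ c\sqrt{\log L},
\]
which is \eqref{eq:main} for $\chi\equiv1$.

For a general $\chi$, consider the translates $\chi_u=\chi(\cdot+u/L)$, $u\in\T$. Then
\[
 \frac1{L^2}\sum_{u\in\T}\LL_{\chi_u}=\overline\chi_L\,W,\qquad \overline\chi_L=\frac1{L^2}\sum_{v\in\T}\chi(v/L)\to1 .
\]
The law of $g$ is invariant under translations, so all the variables $\langle\LL_{\chi_u}\rangle_b$ have the same law. By the triangle inequality,
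\[
 \E\,\bigl|\langle\LL_\chi\rangle_b-\E\langle\LL_\chi\rangle_b\bigr|\ \ge\ |\overline\chi_L|\ \E\,\bigl|\langle W\rangle_b-\E\langle W\rangle_b\bigr| ,
\]
and \eqref{eq:main} follows.
\end{proof}

\begin{thebibliography}{DKLM}

\bibitem[AF]{AF} E.~Acerbi, N.~Fusco, An approximation lemma for $W^{1,p}$ functions, in \emph{Material instabilities in continuum mechanics}, Oxford University Press, 1988, 1--5.

\bibitem[AD]{AD} G.~Acosta, R.~Dur\'an, An optimal Poincar\'e inequality in $L^1$ for convex domains, Proc. Amer. Math. Soc. 132 (2004), 195--202.

\bibitem[AKT]{AKT} M.~Ajtai, J.~Koml\'os, G.~Tusn\'ady, On optimal matchings, Combinatorica 4 (1984), 259--264.

\bibitem[AST]{AST} L.~Ambrosio, F.~Stra, D.~Trevisan, A PDE approach to a 2-dimensional matching problem, Probab. Theory Related Fields 173 (2019), 433--477.

\bibitem[BCT]{BCT} C.~Boutillier, D.~Cimasoni, B.~de Tili\`ere, Minimal bipartite dimers and higher genus Harnack curves, Probab. Math. Phys. 4 (2023), 151--208.

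\bibitem[BT]{BT} C.~Boutillier, B.~de Tili\`ere, Loop statistics in the toroidal honeycomb dimer model, Ann. Probab. 37 (2009), 1747--1777.

\bibitem[BG]{BG} A.~Bufetov, V.~Gorin, Fluctuations of particle systems determined by Schur generating functions, Adv. Math. 338 (2018), 702--781.

\bibitem[BG2]{BG2} A.~Bufetov, V.~Gorin, Fourier transform on high-dimensional unitary groups with applications to random tilings, Duke Math. J. 168 (2019), 2559--2649.

\bibitem[BPZ]{BPZ} A.~Bufetov, L.~Petrov, P.~Zografos, Domino tilings of the Aztec diamond in random environment and Schur generating functions, preprint, 2025.

\bibitem[CG]{CG} L.~Caffarelli, C.~Guti\'errez, Properties of the solutions of the linearized Monge--Amp\`ere equation, Amer. J. Math. 119 (1997), 423--465.

\bibitem[CO]{CO} J.~Cardy, S.~Ostlund, Random symmetry-breaking fields and the XY model, Phys. Rev. B 25 (1982), 6899--6909.

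\bibitem[COSZ]{COSZ} I.~Corwin, N.~O'Connell, T.~Sepp\"al\"ainen, N.~Zygouras, Tropical combinatorics and Whittaker functions, Duke Math. J. 163 (2014), 513--563.

\bibitem[Dub]{Dub} J.~Dub\'edat, Dimers and families of Cauchy--Riemann operators I, J. Amer. Math. Soc. 28 (2015), 1063--1167.

\bibitem[DVP]{DVP} M.~Duits, R.~Van Peski, The Gamma-disordered Aztec diamond, preprint, 2025.

\bibitem[DKLM]{DKLM} H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers, I.~Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$, arXiv:2603.06268.

\bibitem[DE]{DE} I.~Dumitriu, A.~Edelman, Matrix models for beta ensembles, J. Math. Phys. 43 (2002), 5830--5847.

\bibitem[GS]{GS} C.~Garban, A.~Sep\'ulveda, Statistical reconstruction of the GFF and KT transition, J. Eur. Math. Soc. 26 (2024), 639--694.

\bibitem[GI]{GI} T.~George, G.~Inchiostro, Dimers and Beauville integrable systems, preprint, 2022.

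\bibitem[GMT]{GMT} A.~Giuliani, V.~Mastropietro, F.~Toninelli, Height fluctuations in interacting dimers, Ann. Inst. Henri Poincar\'e Probab. Stat. 53 (2017), 98--168.

\bibitem[GK]{GK} A.~Goncharov, R.~Kenyon, Dimers and cluster integrable systems, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 747--813.

\bibitem[GLL]{GLL} S.~Guruswamy, A.~LeClair, A.~Ludwig, $gl(N|N)$ super-current algebras for disordered Dirac fermions in two dimensions, Nuclear Phys. B 583 (2000), 475--512.

\bibitem[Gu]{Gu} C.~Guti\'errez, \emph{The Monge--Amp\`ere equation}, Birkh\"auser, 2001.

\bibitem[Hu]{Hu} J.~Huang, Height fluctuations of lozenge tilings of polygons, arXiv:2609.04789.

\bibitem[Ke]{Ke} R.~Kenyon, Height fluctuations in the honeycomb dimer model, Comm. Math. Phys. 281 (2008), 675--709.

\bibitem[KLRR]{KLRR} R.~Kenyon, W.~Y.~Lam, S.~Ramassamy, M.~Russkikh, Dimers and circle patterns, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 863--901.

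\bibitem[KO]{KO} R.~Kenyon, A.~Okounkov, Planar dimers and Harnack curves, Duke Math. J. 131 (2006), 499--524.

\bibitem[KOS]{KOS} R.~Kenyon, A.~Okounkov, S.~Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006), 1019--1056.

\bibitem[MR]{MR} G.~Mikhalkin, H.~Rullg\aa rd, Amoebas of maximal area, Int. Math. Res. Not. 2001, no.~9, 441--451.

\bibitem[MT]{MT} Q.~Moulard, F.~Toninelli, Dimers with layered disorder, preprint, 2025.

\bibitem[PR]{PR} M.~Passare, H.~Rullg\aa rd, Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope, Duke Math. J. 121 (2004), 481--507.

\bibitem[P+]{PRL} A.~Perret, Z.~Ristivojevic, P.~Le Doussal, G.~Schehr, K.~Wiese, Super-rough glassy phase of the random field XY model in two dimensions, Phys. Rev. Lett. 109 (2012), 157205.

\bibitem[Pe]{Pet} L.~Petrov, Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field, Ann. Probab. 43 (2015), 1--43.

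\bibitem[Se]{Sep} T.~Sepp\"al\"ainen, Scaling for a one-dimensional directed polymer with boundary conditions, Ann. Probab. 40 (2012), 19--73.

\bibitem[Sp]{Sp} H.~Spohn, Generalized Gibbs ensembles of the classical Toda chain, J. Stat. Phys. 180 (2020), 4--22.

\bibitem[TD]{TD} J.~Toner, D.~DiVincenzo, Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder, Phys. Rev. B 41 (1990), 632--650.

\bibitem[ZLH]{ZLH} C.~Zeng, P.~Leath, T.~Hwa, Thermodynamics of mesoscopic vortex systems in $1+1$ dimensions, Phys. Rev. Lett. 83 (1999), 4860--4863.

\end{thebibliography}

\end{document}
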